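# Rational Points on Hypersurfaces and the Integers Represented by a Form

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a smooth hypersurface of dimension $r$ and degree $d\ge\max\{2r,8\}$, we show that $O(B^{(r+1)/d^{1/r}+\varepsilon})$ rational points of height at most $B$ lie outside the locus of curves of small degree. This extends Salberger's bound for surfaces to every dimension. We obtain paucity for equal sums of three $d$th powers whenever $d\ge 8$. We also give asymptotic formulas for the number of integers represented by non-singular forms and by decomposable forms in three or more variables.

## Introduction

Let $X\subset\mathbb P^{r+1}$ be a smooth hypersurface of degree $d$ defined over $\mathbb Q$. We represent a rational point by a primitive integer vector $z$ and call $|z|=\max|z_i|$ its height. For a subset $U$ of projective space, let $U(B)$ be the set of its rational points of height at most $B$, and let $N(U,B)=\#U(B)$. For surfaces one has the following theorem of Salberger.

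**[S3, Theorem 0.5].** *Let $r=2$, and let $U$ be the complement in $X$ of the curves of degree at most $d-2$. Then $N(U,B)\ll_{d,\varepsilon}B^{3/\sqrt d+\varepsilon}$.*

For any $r$, Heath-Brown's determinant method [HB] places $X(B)$ on $O(B^{(r+1)/d^{1/r}+\varepsilon})$ divisors of bounded degree. To get from divisors down to points one repeats the method, and each repetition costs another power of $B$. The exponents of Salberger and Wooley [SW] are therefore sums over the intermediate dimensions. So are those of Lutsko, Rome and Technau [LRT], who treat diagonal hypersurfaces and ask for non-diagonal analogues. Our main result is that only the first step has to be paid for.

**Theorem 1.** *Suppose $r\ge3$ and $d\ge\max\{2r,8\}$. Let $Z$ be the Zariski closure of the union of the irreducible curves on $X$ of degree at most $d-r$. Then $Z\ne X$, $\deg Z\ll_{r,d}1$, and*
$$N(X\setminus Z,B)\ll_{r,d,\varepsilon}B^{(r+1)/d^{1/r}+\varepsilon}.$$

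Verzobio [V] conjectures that $N(X,B)\ll B^{r-1+\varepsilon}$ uniformly for $r,d\ge3$. He proves this for $d\ge50$, and for $d\ge15$ when $r=3$; the case $r\ge27$ is due to Marmon. Theorem 1 gives further cases.

**Corollary 1.** *Under the hypotheses of Theorem 1, $N(X,B)\ll_{r,d,\varepsilon}B^{r-1+\varepsilon}$.*

In larger degree we reach the best possible exponent. An $\ell$-plane means a linear subspace of dimension $\ell$.

**Theorem 2.** *Let $r\ge3$ and $\ell=[r/2]$. Suppose that $d\ge8$ if $r=4$, that $d\ge2^{r+2}$ if $r\ge6$ is even, and that $d\ge3^{r+1}$ if $r$ is odd. Then*
$$N(X,B)\ll B^{\ell+1}.$$
*All but $O(B^{\ell+1-\delta})$ points of $X(B)$ lie on $\ell$-planes in $X$ defined over $\mathbb Q$. For even $r$ there are only $O(1)$ such planes. Here $\delta>0$ and the implied constants depend only on $r$ and $d$.*

Conclusions of this kind were first obtained in [SW], for degrees growing faster than exponentially in $r$. What is new in Theorem 2 is the range of $d$.

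**Corollary 2.** *Suppose $n=3$ and $d\ge8$, or $n\ge4$ and $d\ge4^n$. Then*
$$x_1^d+\dots+x_n^d=y_1^d+\dots+y_n^d\tag1$$
*has $n!B^n+O(B^{n-\delta})$ solutions in positive integers at most $B$. The number of integers up to $m$ which are sums of $n$ positive $d$th powers is*
$$\frac{\Gamma(1+1/d)^n}{n!\,\Gamma(1+n/d)}\,m^{n/d}+O(m^{(n-\delta)/d}).$$

For $n=3$ this was proved for $d\ge33$ by Browning and Heath-Brown [BH], and for $d>25$ by Salberger [S1]. For general $n$ the condition in [SW] is of size $(2n)^{4n}$.

Now let $F$ be a form of degree $d$ in $n\ge2$ variables with integer coefficients. Let $R_F(m)$ be the number of integers of absolute value at most $m$ which $F$ represents, and let $V(F)$ be the volume of the real region $|F|\le1$. For binary forms of degree $d\ge3$ with non-zero discriminant, Erdős and Mahler [EM] showed that $R_F(m)\gg m^{2/d}$, and Stewart and Xiao [SX] found the asymptotic formula. We give versions of both results in more variables.

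Let $\operatorname{Aut}F$ be the group of $A\in\mathrm{GL}_n(\mathbb Q)$ with $F\circ A=F$, and call two vectors *equivalent* if they lie in the same orbit. When this group is finite, put
$$\mu(x)=\#\{A\in\operatorname{Aut}F: Ax\in\mathbb Z^n\}\qquad(x\in\mathbb Z^n).$$
This function is periodic, so $1/\mu$ has a positive rational mean value $W_F$. The formula we aim for is
$$R_F(m)=W_FV(F)\,m^{n/d}+O_F(m^{n/d-\delta})\quad\text{for some }\delta>0.\tag2$$

**Theorem 3.** *Let $F$ be non-singular and positive definite, with $n$ and $d$ as in Corollary 2. Then $\operatorname{Aut}F$ is finite and (2) holds.*

A form is *decomposable* if it is a product of linear forms over $\mathbb C$. It is of *finite type* if its restriction to every non-zero rational subspace, including the whole space, has finite volume $V$. Such a form has no non-trivial rational zero. The number of representations is known by a theorem of Thunder.

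**[T, Theorem 3].** *Let $F$ be decomposable, of finite type, and not proportional to a power of a definite binary quadratic form. Then $|F(x)|\le m$ has $V(F)m^{n/d}+O_F(m^{n/d-\delta})$ integer solutions, for some $\delta>0$.*

For these forms the hypersurface $F(x)=F(y)$ is singular once $n\ge3$, and it contains linear spaces of codimension one. Theorem 2 does not apply, but its method does.

**Theorem 4.** *Let $F$ be a decomposable form of finite type with finite automorphism group. If $F$ has at least $(2n)^{4n}$ pairwise non-proportional linear factors, then (2) holds.*

We do not obtain (2) in small degree. The order of magnitude, however, needs no condition on the degree.

**Theorem 5.** *Let $F$ be a decomposable form with finite automorphism group and no non-trivial rational zero. Then $R_F(m)\gg_F m^{n/d}$. If $F$ is also of finite type, then $R_F(m)\asymp_F m^{n/d}$.*

The determinant estimate in Lemma 2 follows Bombieri and Pila [BP] and Heath-Brown [HB]. Comparing the auxiliary varieties attached to neighbouring squarefree moduli is an idea of Salberger [S3, Lemma 3.2]. The new step, in Proposition 1, uses Ramsey's theorem to repeat that comparison in every dimension at negligible cost.

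Throughout, $B$ and $m$ are large, and the positive number $\delta$ may change from line to line.

## 1. Preparatory Lemmas

Varieties are taken over $\mathbb C$. The degree of a closed set is the sum of the degrees of its irreducible components. We freely use Bézout's inequality, and the fact that linear projection does not increase degrees.

**Lemma 1.** *In the following, constants depend only on $M$, $D$ and $\varepsilon$.*

*(a) Let $Y\subset\mathbb A^M$ be closed, of dimension $k$ and degree at most $D$, and let $1\le q\le B$. Each residue class modulo $q$ contains $O((B/q)^k)$ integer points of $Y$ with $|z|\le B$. If $Y$ is irreducible and is not an affine subspace defined over $\mathbb Q$, the bound improves to $O((B/q)^{k-1/2+\varepsilon})$.*

*(b) Let $Y\subset\mathbb P^{M-1}$ be closed, of dimension $k$ and degree at most $D$. The rational points of $Y$ have $O(p^k)$ different reductions modulo a prime $p$.*

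*Proof.* Over any field, a closed set of dimension $k$ and degree $D$ has at most $Ds^k$ points in a grid of side $s$. This gives the first bound in (a).

If $Y$ is not defined over $\mathbb Q$, its integer points lie in its intersection with a distinct conjugate, and the second bound follows from the first. Otherwise we translate and dilate $Y$ and apply Pila's theorem [P]. That theorem gives the uniform bound $O(B^{k-1+1/\nu+\varepsilon})$ for an irreducible variety of degree $\nu$.

For (b), any $k+2$ coordinates satisfy a non-trivial homogeneous relation of degree at most $D$ on $Y$. On the rational points they therefore satisfy one with coprime integer coefficients. Modulo $p$ these relations define a cone of dimension at most $k+1$ and bounded degree. The cone has $O(p^{k+1})$ points over $\mathbb F_p$, and so contains $O(p^k)$ lines through the origin. ∎

Let $\theta>0$. Call an irreducible projective variety $W$ of dimension $k$ *$\theta$-small* if $k=0$ or
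$$\deg W\le\Big(\frac{k+1}{k\theta}\Big)^k.$$

**Lemma 2.** *Let $W\subset\mathbb P^{M-1}$ be irreducible, of degree at most $D$, and not $\theta$-small. There is a form $h_W$ of degree $O(1)$, with integer coefficients of size $B^{O(1)}$, which does not vanish identically on $W$ and has the following property.*

*Suppose $q\ge B^\theta$ is squarefree, $a\in\mathbb P^{M-1}(\mathbb Z/q)$, and $h_W(a)$ is a unit. Then the points of $W(B)$ reducing to $a$ are zeros of a form $h_{W,q,a}$ of degree $O(1)$ which does not vanish identically on $W$. The constants depend only on $M$, $D$ and $\theta$.*

*Proof.* Put $k=\dim W$ and $\nu=\deg W$. Choose linear forms $u_0,\dots,u_k$ with bounded integer coefficients and no common zero on $W$. This can be done one form at a time, since each has only $O(1)$ components to avoid. The map $u:W\to\mathbb P^k$ is finite of degree $\nu$. For each coordinate $z_j$, the image of $W$ under $(u,z_j)$ is defined by an irreducible form $g_j(U,T)$ which has degree at most $\nu$ and involves $T$.

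Consider the forms of degree $\deg g_j$ vanishing at $(u(z),z_j)$ for all $z\in W(B)$. They are the solutions of a linear system with integer coefficients of size $B^{O(1)}$, and $g_j$ is one of them. By Cramer's rule there is a non-zero integer solution $g$ of size $B^{O(1)}$.

If $g$ is not proportional to $g_j$, take $h_W=g(u,z_j)$. This form vanishes on $W(B)$ but not on $W$, so the required property is vacuous. We may therefore assume that every $g_j$ has integer coefficients of size $B^{O(1)}$. Put
$$h_W=u_0\prod_j\frac{\partial g_j}{\partial T}(u,z_j).$$

The function field of the cone over $W$ has degree $\nu$ over $\mathbb C(u_0,\dots,u_k)$. It therefore has a basis of $\nu$ monomials in $z$ of degree less than $\nu$. Let $t$ be large. Multiplying these by monomials in $u$, we obtain $s=\nu\binom{t-\nu+k}{k}$ integer forms $f_1,\dots,f_s$ of degree $t$ which are linearly independent on $W$.

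Take $s$ points $z^{(1)},\dots,z^{(s)}$ of $W(B)$ reducing to $a$, and let $\Delta=\det(f_i(z^{(l)}))$. Then $\Delta\ll_t B^{ts}$.

Let $p\mid q$, and scale each point by a $p$-adic unit so that $u_0=1$. The points are now congruent modulo $p$. By Hensel's lemma applied to the $g_j$, their coordinates are given by fixed power series over $\mathbb Z_p$ in the $k$ quantities $u_i-u_i(z^{(1)})$, which lie in $p\mathbb Z_p$. Expanding $\Delta$ shows that $p^\omega\mid\Delta$, where $\omega$ is the least possible sum of the degrees of $s$ distinct monomials in $k$ variables. Hence $q^\omega\mid\Delta$.

As $t\to\infty$,
$$\omega\sim\frac k{k+1}(k!\,s)^{1/k}s\sim\frac k{k+1}\nu^{1/k}\,ts.$$
Since $W$ is not $\theta$-small, we can fix $t=O(1)$ with $\theta\omega>ts+1$. Then $\Delta=0$ for large $B$. The matrix of values of the $f_i$ at all points of $W(B)$ reducing to $a$ thus has rank less than $s$. A non-trivial linear combination of the $f_i$ serves as $h_{W,q,a}$. ∎

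We shall often form the union of all irreducible subvarieties $W$ of a hypersurface over $\mathbb Q$ which have a given dimension and degree at most $E$. Sometimes we also require that a given projection be dominant on $W$. By the theory of Chow varieties, such a union is constructible and defined over $\mathbb Q$. Its closure has degree bounded in terms of $E$, the ambient dimension and the degree of the hypersurface.

If $Y$ is a component of this closure, a point of $Y$ which is generic over $\overline{\mathbb Q}$ lies on one of the $W$. That $W$ is contained in $Y$, since the point lies on no other component. The next lemma applies in this situation.

**Lemma 3.** *Let $Y\subset\mathbb A^M$ be irreducible and defined over $\overline{\mathbb Q}$. Let $W\subset Y$ be irreducible of degree at most $E$, and suppose $W$ contains a point of $Y$ which is generic over $\overline{\mathbb Q}$. Put $\Omega=\mathbb C(W)$. Let $\mathcal T\subset\Omega^M$ be the space of vectors $(\partial z_1,\dots,\partial z_M)$, where $\partial$ runs over all derivations of the field $\Omega$.*

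*Then $\dim_\Omega\mathcal T=\dim Y$. For every subspace $U\subset\mathbb Q^M$, the space $\mathcal T\cap(U\otimes\Omega)$ is spanned by vectors whose entries are polynomials in $z$ of degree at most $ME$.*

*Proof.* The subfield $\overline{\mathbb Q}(z_1,\dots,z_M)$ of $\Omega$ is the function field of $Y$. This gives the dimension of $\mathcal T$.

After a rational change of coordinates, we may assume that $U$ is a coordinate subspace, of dimension $u\ge1$, and that $z_1,\dots,z_w$ is a transcendence basis of $\Omega/\mathbb C$. Adjoin to these a transcendence basis of $\mathbb C/\overline{\mathbb Q}$. The vectors given by the resulting partial derivatives $\partial$ span $\mathcal T$. Each such $\partial$ maps $\mathbb C$ into $\mathbb C$, and maps $z_1,\dots,z_w$ into $\{0,1\}$.

For $j>w$ there is an irreducible relation $g_j(z_1,\dots,z_w,z_j)=0$ on $W$ of degree at most $E$. Put $b_j=\partial g_j/\partial z_j$, which is non-zero in $\Omega$, and put $b_j=1$ for $j\le w$. Applying $\partial$ to the relation shows that $b_j\,\partial z_j$ is a polynomial of degree at most $E$. So after the $j$th coordinate is multiplied by $b_j$, the space $\mathcal T$ is spanned by polynomial vectors of degree at most $E$.

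We now impose the vanishing of $M-u$ coordinates. By Cramer's rule the resulting subspace is spanned by polynomial vectors of degree at most $(M-u+1)E$. Undoing the scaling and clearing denominators adds at most $(u-1)E$ to the degree. ∎

The following is a case of what commutative algebraists call colon capturing.

**Lemma 4.** *Let $R$ be a graded domain which is finite over a polynomial ring $S=\mathbb C[f_1,\dots,f_w]$, where the $f_i$ are homogeneous of degree $\tau$. If $\sum a_if_i=0$, with the $a_i\in R$ homogeneous of the same degree less than $\tau$, then every $a_i$ is zero.*

*Proof.* Suppose $a_w\ne0$. Let $\nu$ be the degree of the extension of fraction fields, and let $\operatorname{Nm}$ be its norm. Since $S$ is integrally closed, $\operatorname{Nm}(\sum_{i<w}a_iT_i)$ is a form of degree $\nu$ in the $T_i$ with coefficients in $S$. Putting $T_i=f_i$ gives
$$\operatorname{Nm}(a_w)f_w^\nu\in(f_1,\dots,f_{w-1})^\nu S.$$
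As $S$ is a polynomial ring, $\operatorname{Nm}(a_w)$ itself lies in this ideal. But it is non-zero and homogeneous of degree $\nu\deg a_w<\nu\tau$, a contradiction. ∎

In the rest of this section $F$ is decomposable and fixed, and constants may depend on it. Let $L_1,\dots,L_s$ be its pairwise non-proportional linear factors, scaled to have coefficients in the ring of integers $\mathcal O$ of a number field $K$. The next lemma is in the spirit of Darboux's theory of invariant hypersurfaces.

**Lemma 5.** *Suppose $\rho\ge1$ and $s\ge2^n\rho$. There are indices $i\ne j$ such that $v\cdot\nabla(L_i/L_j)=0$ for every $v\in\mathbb C[x]^n$ of degree at most $\rho$ with $v\cdot\nabla F=0$.*

*Proof.* Let $\mathcal D$ be the set of $v\in\mathbb C[x]^n$ such that $L_i(x)$ divides $L_i(v)$ for all $i$. It contains the vector $x$, and also every $v$ with $v\cdot\nabla F=0$. If $u,v\in\mathcal D$, then $(u\cdot\nabla)v\in\mathcal D$.

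Let $S_k$ be the $\mathbb C(x)$-span of the members of $\mathcal D$ of degree at most $2^k\rho$. Take the least $k\ge0$ with $S_k=S_{k+1}$, and call this space $S$. Then $(u\cdot\nabla)v\in S$ for all $u,v\in S$. Also $S$ has a basis $v_1,\dots,v_t\in\mathcal D$ with $\deg v_l\le2^{l-1}\rho$. A non-zero maximal minor $\Delta$ of this basis has degree less than $2^n\rho$, so $\deg\Delta<s$.

After permuting the coordinates, $S$ is the row space of a matrix $(I\ A)$ whose entries are regular where $\Delta\ne0$. Differentiating a row along $u\in S$ gives an element of $S$ whose first $t$ entries vanish. Hence $(u\cdot\nabla)A=0$.

For a point $\xi$ with $\Delta(\xi)\ne0$, let $S(\xi)$ be the row space of $(I\ A(\xi))$. It is spanned by the $v_l(\xi)$ and contains $\xi$. For constant $c$, the vector field $c(I\ A)$ is constant along its own trajectories. These are therefore straight lines, and $A$ is constant on them. It follows that
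$$S(\zeta)=S(\xi)\quad\text{whenever }\zeta\in S(\xi)\text{ and }\Delta(\zeta)\ne0.$$

Suppose also that $F(\xi)\ne0$. If such a $\zeta$ had $L_i(\zeta)=0$, then $L_i$ would vanish at every $v_l(\zeta)$. It would then vanish on $S(\xi)$, and in particular at $\xi$, which is impossible. Thus on $S(\xi)$ every $L_i$ divides the non-zero polynomial $\Delta$.

Since $s>\deg\Delta$, two of the $L_i$ are proportional on $S(\xi)$. One pair $(i,j)$ serves for a Zariski dense set of $\xi$. For this pair, $L_i(v)L_j(x)=L_j(v)L_i(x)$ for all $v\in S$. ∎

**Lemma 6.** *Let $P_1,P_2\in\mathcal O[y_1,\dots,y_n]$ be non-zero and coprime over $\mathbb C$. For all but $O(B^{n-\delta})$ integer vectors $y$ with $|y|\le B$, the ideal $(P_1(y),P_2(y))$ is non-zero and has norm at most $B^{1/5}$.*

*Proof.* We may assume that $P_1$ has degree $k\ge1$. After a unimodular substitution, its coefficient of $y_1^k$ is a non-zero constant $c$. The resultant of $P_1$ and $P_2$ with respect to $y_1$ is a non-zero polynomial. Discard the $O(B^{n-1})$ vectors where it vanishes, and fix $y_2,\dots,y_n$.

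The ideal in question divides the value of the resultant, so it is one of $O(B^\varepsilon)$ ideals $\mathfrak a$. Suppose $\mathfrak a$ divides $P_1(y)$ for distinct values $t_0,\dots,t_k$ of $y_1$. By Lagrange interpolation it divides $c\prod_{i<j}(t_i-t_j)$. If its norm exceeds $B^{1/5}$ and $\delta$ is small, an interval of length $B^{2\delta}$ therefore contains at most $k$ such values. Summing over intervals, ideals and $y_2,\dots,y_n$ proves the lemma. ∎

For a fixed $c>0$, let $\Lambda$ be the set of $\lambda\in K^\times$ of height at most $B^c$ such that $(\lambda)$ is a quotient of two integral ideals of norm at most $B^{1/5}$. There are $O(B^{2/5})$ pairs of such ideals, and $(\log B)^{O(1)}$ units of height $B^{O(1)}$. Hence $\#\Lambda\ll B^{1/2}$.

**Lemma 7.** *Suppose $F$ has no non-trivial rational zero, and fix $\Psi\in K[y]$. For all but $O(B^{n-1/2})$ integer vectors $y$ with $|y|\le B$, every $x\in\mathbb Z^n$ satisfying*
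$$F(x)=F(y),\qquad L_1(x)\in\Lambda\cdot\Psi(y)$$
*is equivalent to $y$.*

*Proof.* The map $L_1:\mathbb Q^n\to K$ is injective, so it has a $\mathbb Q$-linear left inverse $\pi$. If $L_1(x)=\lambda\Psi(y)$, then $x=\Phi_\lambda(y)$, where $\Phi_\lambda(y)=\pi(\lambda\Psi(y))$. This is a polynomial map over $\mathbb Q$ of degree at most $\deg\Psi$.

For each $\lambda\in\Lambda$ with $F\circ\Phi_\lambda\ne F$, discard the $O(B^{n-1})$ zeros of the difference.

Suppose instead that $F\circ\Phi_\lambda=F$. Since $F$ has no non-trivial rational zero, it does not vanish identically on the top homogeneous part of $\Phi_\lambda$. So $\Phi_\lambda$ has degree one. For the same reason, $\Phi_\lambda(y)=0$ exactly when $y=0$. Hence $\Phi_\lambda\in\operatorname{Aut}F$. ∎

## 2. Intermediate Results

**Proposition 1.** *Let $X\subset\mathbb P^{M-1}$ be any closed set of degree at most $D$, and let $\theta,\varepsilon>0$. There is a set $\mathcal Q$ of $O(1)$ squarefree integers $q$, each with $O(1)$ prime factors and with $B^\theta\le q\ll B^{\theta+\varepsilon}$. For each $q\in\mathcal Q$ and $a\in\mathbb P^{M-1}(\mathbb Z/q)$ there is a list $\mathcal L(q,a)$ of $O(1)$ $\theta$-small subvarieties of $X$. These can be chosen so that every $z\in X(B)$ lies on a member of $\mathcal L(q,z\bmod q)$ for some $q\in\mathcal Q$. The constants depend only on $M$, $D$, $\theta$ and $\varepsilon$.*

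*Proof.* Put $r=\dim X$, $\eta=\varepsilon/(M+1)$ and $b=\lceil\theta/\eta\rceil$. Let $\mathcal P$ be a set of $P_0$ primes in $[B^\eta,2B^\eta]$, where the constant $P_0$ will be chosen later. For $I\subset\mathcal P$ let $q_I$ be the product of the primes in $I$. Let $\mathcal Q$ consist of the $q_I$ with $b\le|I|\le b+r$. These have the stated size.

For $0\le j\le r$, $|I|=b+j$ and a point $a$ modulo $q_I$, we define a list $\mathcal M(I,a)$ of irreducible subvarieties of $X$. When $j=0$ it consists of the components of $X$. When $|J|=b+j+1$, the list $\mathcal M(J,a)$ consists of:

1. the members of the lists $\mathcal M(I,a\bmod q_I)$, for $I\subset J$ with $|I|=b+j$;
2. the components of the intersection of any two varieties in (1);
3. for each $W$ in (1) which is not $\theta$-small, the components of $W\cap\{h_W=0\}$ and, if $h_W(a)$ is a unit, those of $W\cap\{h_{W,q_J,a}=0\}$.

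By Lemma 2 and Bézout's inequality, the lengths of the lists and the degrees of their members are bounded *independently of $P_0$*. Hence there is a constant $c$, also independent of $P_0$, such that any non-zero value $h_W(z)$ with $|z|\le B$ is divisible by at most $c$ primes of $\mathcal P$.

Put $P_r=b+r$. By Ramsey's theorem, choose $P_{r-1},\dots,P_0$ in turn so that the following holds. Whenever the $(b+j+1)$-element subsets of a set of size $P_j$ are coloured with two colours, there is a monochromatic set of size $P_{j+1}+c$.

Let $\mathcal L(q_I,a)$ consist of the $\theta$-small members of $\mathcal M(I,a)$. Suppose that $z\in X(B)$ lies on no member of any $\mathcal L(q,z\bmod q)$. We prove the following by induction on $j\le r$.

> There is a set $\mathcal P_j\subset\mathcal P$ of $P_j$ primes such that, for every $I\subset\mathcal P_j$ with $|I|=b+j$, the list $\mathcal M(I,z\bmod q_I)$ has a member $W_I\ni z$ of dimension at most $r-j$.

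This is clear for $j=0$. Assume it for some $j<r$. Colour a $(b+j+1)$-element set $J\subset\mathcal P_j$ red if the $W_I$ with $I\subset J$ all coincide, and blue otherwise. Let $\mathcal P'$ be a monochromatic set of size $P_{j+1}+c$.

Suppose $\mathcal P'$ is blue. Each $J\subset\mathcal P'$ then gives two distinct irreducible varieties through $z$, both of dimension at most $r-j$. Their intersection has dimension at most $r-j-1$. Its component through $z$ appears in (2), and we take it as $W_J$.

Suppose $\mathcal P'$ is red. Any two $(b+j)$-element subsets of $\mathcal P'$ are joined by a sequence of exchanges of one prime. So all the $W_I$ with $I\subset\mathcal P'$ equal a single variety $W$, which by assumption is not $\theta$-small. If $h_W(z)=0$, then (3) supplies $W_J$ for every $J\subset\mathcal P'$. If $h_W(z)\neq0$, delete from $\mathcal P'$ the at most $c$ primes which divide it. For every $J$ in the remaining set, $z$ is a zero of $h_{W,q_J,z}$, and (3) again supplies $W_J$.

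This completes the induction. For $j=r$ it puts the point $z$ itself in a list. Since a point is $\theta$-small, this is a contradiction. ∎

We call a triple $(q,a,W)$ with $W\in\mathcal L(q,a)$ a *piece*, and assign each $z\in X(B)$ to a piece with $a=z\bmod q$ and $z\in W$. Two facts will be used repeatedly.

- By Lemma 1(b), the points of a closed set of dimension $k$ and bounded degree are assigned to $O(q^k)$ pieces with a given modulus $q$.
- The integer vectors representing the points of one piece, primitive or not, lie in at most $q$ residue classes modulo $q$.

The next result extends the known finiteness theorems for curves of small degree on a surface (Colliot-Thélène's appendix to [HB]) and for middle-dimensional linear spaces on a hypersurface (due to Starr).

**Proposition 2.** *Let $X\subset\mathbb P^{r+1}$ be a smooth hypersurface of degree $d$ over $\mathbb Q$, and suppose $(r+2)E<d-1$. Let $X_k$ be the closure of the union of the irreducible $k$-dimensional subvarieties of $X$ of degree at most $E$. Then $\deg X_k\ll_{r,d}1$ and $\dim X_k\le r-k$.*

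*Proof.* The bound for the degree was noted before Lemma 3. Let $G$ define $X$, and put $M=r+2$ and $w=k+1$. Let $Y$ be the cone over a component of $X_k$. Let $W\subset Y$ be the cone over a $k$-dimensional variety of degree at most $E$, chosen as in Lemma 3.

The partial derivatives of $G$ have no common zero except the origin. We can therefore choose $u_1,\dots,u_w\in\mathbb Q^M$ so that the forms $f_i=u_i\cdot\nabla G$ have no common zero on $W\setminus\{0\}$. The ring $\mathbb C[W]$ is then finite over the polynomial ring $\mathbb C[f_1,\dots,f_w]$. In particular, the $u_i$ span a space $U$ of dimension $w$.

If $\dim Y+w>M$, then $\mathcal T\cap(U\otimes\Omega)\ne0$. By Lemma 3 this space contains a non-zero vector $\sum a_iu_i$, where the $a_i$ are polynomials of degree at most $ME<d-1$. Differentiating $G=0$ gives $\sum a_if_i=0$ on $W$. A homogeneous part of this relation contradicts Lemma 4. Hence $\dim Y\le M-w$, which is the assertion. ∎

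Say that a form $F$ has *property (P)* if, for some $\delta>0$ and all large $B$, one can discard $O(B^{n-\delta})$ integer vectors with $|x|\le B$ so that any two remaining vectors with the same value of $F$ are equivalent.

**Proposition 3.** *Let $F$ be decomposable, with no non-trivial rational zero and with at least $(2n)^{4n}$ pairwise non-proportional linear factors. Then $F$ has property (P).*

*Proof.* Put $E=3n^{2n-2}$ and $\rho=n(2n+1)E^2$. Then $2^n\rho\le(2n)^{4n}$. Number the factors so that the pair given by Lemma 5 is $L_1,L_2$, and put $\varphi=L_1/L_2$.

Apply Proposition 1 to the hypersurface $F(x)=F(y)$ in $\mathbb P^{2n-1}$. Choose $\theta+\varepsilon<1/n$, with $\theta$ so close to $1/n$ that every $\theta$-small subvariety has degree at most $E$.

First consider the pieces for which the cone over $W$ does not dominate the $x$-space. By Lemma 1(a), those with modulus $q$ involve
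$$\ll q^{2n-2}\cdot q\,(B/q)^{n-1}=B^{n-1}q^n\ll B^{n-\delta}$$
vectors $x$. Discard these, along with the zero vector.

Let $X^\circ\subset\mathbb A^{2n}$ be the closure of the union of the irreducible $n$-dimensional subvarieties of $F(x)=F(y)$ which have degree at most $E$ and dominate the $x$-space. It does not depend on $B$. Taking general affine sections shows that $X^\circ$ contains the cones of all the other pieces. So it suffices to treat the solutions on one component $Y$ of $X^\circ$.

*We claim that $\varphi(x)$ is algebraic over $\overline{\mathbb Q}(y)$ on $Y$.* Choose one of these $n$-dimensional varieties $W\subset Y$ as in Lemma 3, and let $U=\mathbb Q^n\times\{0\}$. Then $\mathcal T\cap(U\otimes\Omega)$ is spanned by vectors $(v,0)$, where $v$ is a polynomial vector in $(x,y)$ of degree at most $2nE$. Each satisfies $v\cdot\nabla F(x)=0$ on $W$.

The extension $\Omega/\mathbb C(x)$ has degree at most $E$, so it has a basis of monomials $\beta$ of degree less than $E$. If $f$ is a polynomial of degree at most $k$, its graph over $W$ has degree at most $kE$. Projecting the graph shows that the minimal equation of $f$ over $\mathbb C[x]$ has total degree at most $kE$. Hence $\operatorname{Tr}f$ is a quotient of polynomials in $x$ of degree at most $kE$.

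After denominators are cleared, $\operatorname{Tr}(\beta v)$ is therefore a polynomial vector in $x$ of degree at most $\rho$. It is orthogonal to $\nabla F$, so by Lemma 5 it is orthogonal to $\nabla\varphi$. Thus $\operatorname{Tr}(\beta\,v\cdot\nabla\varphi)=0$ for all $\beta$, and so $v\cdot\nabla\varphi=0$. Every derivation of $\Omega$ which kills $y$ therefore kills $\varphi(x)$. This proves the claim.

It follows that $H(\varphi(x),y)=0$ on $Y$ for some absolutely irreducible polynomial $H(T,y)$. After enlarging $K$ we may assume its coefficients lie in $\mathcal O$. There are three cases.

If $\deg_TH=0$, discard the $O(B^{n-1})$ zeros $y$ of $H$.

If $\deg_TH\ge2$, discard the $y$ for which $H(T,y)$ has a root in $K$. They form a thin set, so there are $O(B^{n-1/2}\log B)$ of them by Cohen's form of Hilbert's irreducibility theorem [Se, Proposition 3.2.1 and Theorem 3.4.4].

If $\deg_TH=1$, write $H=\Psi_2(y)T-\Psi_1(y)$, where $\Psi_1$ and $\Psi_2$ are non-zero and coprime. Discard the exceptions in Lemma 6 for the pairs $(L_1,L_2)$ and $(\Psi_1,\Psi_2)$. A remaining solution on $Y$ satisfies
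$$(L_1(x),L_2(x))=\lambda\,(\Psi_1(y),\Psi_2(y))$$
for some $\lambda\in K^\times$ of height $B^{O(1)}$. Comparing the ideals generated by the two sides shows that $\lambda\in\Lambda$, for a suitable constant $c$. Lemma 7 with $\Psi=\Psi_1$ completes the proof. ∎

**Proposition 4.** *Suppose $F$ has property (P) and $\operatorname{Aut}F$ is finite. If $F$ is positive definite, or satisfies the hypotheses of [T, Theorem 3], then (2) holds.*

*Proof.* We first show that the part of the region $|F|\le1$ with $|x|>T$ has volume $O(T^{-\kappa})$ for some $\kappa>0$. Since $V(F)$ is finite, $|F|^{-n/d}$ is integrable over the unit sphere. Resolution of singularities reduces such integrals locally to integrals of monomials (see [A]). Hence $|F|^{-(n+\kappa)/d}$ is also integrable for small $\kappa>0$. The assertion now follows in polar coordinates.

Take $B=m^{1/d+\eta}$ with $\eta>0$ small. The region $|F|\le m$, $|x|\le B$ has volume $V(F)m^{n/d}+O(m^{n/d-\kappa\eta})$. By Davenport's lemma [D], each residue class to a fixed modulus contains its expected share of the integer points of this region, with error $O(B^{n-1})$.

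Only $O(m^{n/d-\delta})$ integer solutions of $|F|\le m$ have $|x|>B$. There are none if $F$ is definite. In the other case this follows on comparing the preceding count with [T, Theorem 3].

Outside finitely many proper subspaces, $x$ is equivalent to exactly $\mu(x)$ integer vectors. Summing $1/\mu(x)$, we find that the integer solutions of $|F|\le m$ form
$$W_FV(F)m^{n/d}+O(m^{n/d-\delta})$$
equivalence classes. This number is an upper bound for $R_F(m)$. By (P), all but $O(B^{n-\delta}+m^{n/d-\delta})$ of the classes give distinct values. For small enough $\eta$ this proves (2). ∎

## 3. Proof of Theorems 1 and 2

We shall use the following consequence of the Lefschetz hyperplane theorem:
$$\text{every subvariety of $X$ of dimension greater than $r/2$ has degree divisible by $d$.}\tag3$$

*Proof of Theorem 1.* By [BDELU, Theorem A], a smooth hypersurface of dimension $r$ and degree $d\ge r+2$ is not covered by curves of gonality less than $d-r$. A curve of degree at most $d-r$ has gonality at most $d-r-1$, as one sees by projecting from one of its points. (For a line, use $d-r\ge2$.) Hence $Z\ne X$. The bound for $\deg Z$ was noted before Lemma 3.

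Apply Proposition 1 with $\theta=(r+1)/(rd^{1/r})+\varepsilon$. Let $W\subset X$ be $\theta$-small of dimension $k\ge1$. Then
$$\deg W<\Big(1+\frac{r-k}{k(r+1)}\Big)^kd^{k/r}\le3^{1-k/r}d^{k/r}\le d.$$
By (3) we have $k\le r/2$. The same estimate now gives
$$\deg W<\sqrt{3d}\le\frac d2+1\le d-r+1,$$
where we used $d\ge8$ and $d\ge2r$. Cutting by general linear spaces shows that $W\subset Z$.

Every point of $X(B)$ outside $Z$ is therefore assigned to a piece of dimension zero. There are $O(B^{r(\theta+\varepsilon)})$ such pieces, and each contains one point. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

*Proof of Corollary 1.* For $r\ge3$ we have $((r+1)/(r-1))^r\le8\le d$, so $(r+1)/d^{1/r}\le r-1$. It remains to count the points on $Z$.

Components of dimension at most $r-2$ contribute $O(B^{r-1})$, and so do components not defined over $\mathbb Q$. The others have degree at least $d$, by (3). For an integral variety $Y$ over $\mathbb Q$ of degree at least $4$, Salberger [S3, Theorem 0.3] proves the uniform bound $N(Y,B)\ll B^{\dim Y+\varepsilon}$. This completes the proof. ∎

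*Proof of Theorem 2.* In every case $r+2<d-1$. If $r$ is even, Proposition 2 with $E=1$ and $k=\ell$ shows that $X$ contains $O(1)$ $\ell$-planes. So for even $r$ it suffices to count the points off the rational $\ell$-planes.

**The case $r=4$.** Since $5/8^{1/4}<2.98$, Theorem 1 deals with $X\setminus Z$. By Lemma 1(a), a variety of bounded degree and dimension at most two which is not a rational plane contributes $O(B^{5/2+\varepsilon})$. A component of $Z$ which is not defined over $\mathbb Q$ reduces to this case on intersecting it with a conjugate.

The remaining components of $Z$ are threefolds over $\mathbb Q$ of degree at least $8$, by (3). Salberger [S2] proves that, on a geometrically integral projective threefold over $\mathbb Q$ of degree at least $6$, the complement of the union of all planes has $O(B^{5/2+\varepsilon})$ points of height at most $B$. The constant depends only on $\varepsilon$, the degree and the ambient dimension. This settles the case $r=4$.

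**The case $r\ne4$.** Put $\gamma=r-2\ell+2$, so that $\gamma=2$ for even $r$ and $\gamma=3$ for odd $r$. Apply Proposition 1 with $\theta+\varepsilon<1/\gamma$. Take $\theta$ so close to $1/\gamma$ that $\theta$-small varieties of dimension $k\le r$ have degree less than $3\gamma^k$. Note that
$$q^\gamma\ll B^{1-\delta}\qquad(q\in\mathcal Q).\tag4$$

Since $3\gamma^r\le d$, it follows from (3) that every piece has dimension $k\le\ell$. Its degree is then at most $E=3\gamma^\ell$. We have $(r+2)E<d-1$, because
$$6(\ell+1)2^\ell<4^{\ell+1}-1\quad(\ell\ge3),\qquad(2\ell+3)3^{\ell+1}<9^{\ell+1}-1\quad(\ell\ge1).$$
By Proposition 2, the points assigned to pieces of dimension $k$ lie in a set $X_k$ of dimension at most $r-k$. For each $q$ they therefore occupy $O(q^{r-k})$ pieces.

By Lemma 1(a) and (4), the pieces of dimension $k\le\ell-1$ contribute
$$\ll q^{r-k}\cdot q\,(B/q)^{k+1}=B^{k+1}q^{r-2k}\ll B^\ell q^\gamma\ll B^{\ell+1-\delta}.$$
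The pieces of dimension $\ell$ which are not rational $\ell$-planes contribute, for any $\varepsilon'>0$,
$$\ll q^{r-\ell}\cdot q\,(B/q)^{\ell+1/2+\varepsilon'}\le B^{\ell+1/2+\varepsilon'}q^{\gamma-3/2}.$$
Since $\gamma-3/2\le\gamma/2$, this is also $O(B^{\ell+1-\delta})$ when $\varepsilon'$ is small. This proves the theorem, apart from the bound for $N(X,B)$ when $r$ is odd.

**The planes when $r=2\ell+1$.** Pieces whose $\ell$-plane $W$ is not spanned by $W(B)$ contribute $O(q^{\ell+2}(B/q)^\ell)$, which is acceptable by (4). If $W(B)$ spans $W$, then $N(W,B)\ll B^{\ell+1}/H(W)$. Here $H(W)$ is the determinant of the lattice of integer vectors in the cone over $W$, which is comparable to the Plücker height of $W$. So it suffices to show that $\sum_W H(W)^{-1}\ll1$, the sum being over the rational $\ell$-planes in $X$.

The $\ell$-planes in $X$ form a closed subset of the Grassmannian of bounded degree. Let $\Phi$ be a component of positive dimension. By Proposition 2, its planes sweep out a variety $Y$ of dimension exactly $\ell+1$. By (3), $\deg Y\ge d$.

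If $\dim\Phi\ge2$, infinitely many of the planes pass through a general point of $Y$. They all lie in the tangent space at that point, which forces $Y$ to be linear. So $\Phi$ is a curve.

A general $(\ell+1)$-plane $\Pi$ meets $Y$ in $\deg Y$ points, and each plane of $\Phi$ contains at most one of them. The planes meeting $\Pi$ form a proper hyperplane section of $\Phi$. Thus $\deg\Phi\ge d$.

An integral projective curve over $\mathbb Q$ of degree $\nu$ has $O(\nu^4T^{2/\nu})$ rational points of height at most $T$ [CCDN, Theorem 2]. If $\Phi$ is not defined over $\mathbb Q$, it has $O(1)$ rational points. Since $2/d<1$, dyadic summation gives the required bound. ∎

*Proof of Corollary 2.* Apply Theorem 2 to (1), with $r=2n-2$. Summing over multiples of primitive vectors, we see that $O(B^{n-\delta})$ integer solutions lie outside the rational $n$-dimensional subspaces of (1).

On such a subspace, take $n$ of the coordinates as free variables $T_i$. We get an identity $\sum\pm T_i^d=\sum\pm M_j(T)^d$, with $n$ rational linear forms $M_j$. Comparing Hessians shows that the $M_j$ are multiples of the $T_i$ in some order. The multipliers are then $\pm1$. A solution in positive integers on the subspace therefore has $y$ a permutation of $x$. This proves the first statement.

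The second follows, since the positive part of the region $\sum x_i^d\le m$ has volume $\Gamma(1+1/d)^n\,\Gamma(1+n/d)^{-1}m^{n/d}$. ∎

## 4. Proof of Theorems 3, 4 and 5

*Proof of Theorem 3.* The hypersurface $F(x)=F(y)$ is smooth of dimension $2n-2$. By Theorem 2 its cone contains finitely many rational $n$-dimensional subspaces, and $O(B^{n-\delta})$ integer solutions with $|x|,|y|\le B$ lie outside them.

Since $F$ is definite, both projections are injective on each of these subspaces. The subspaces are therefore exactly the graphs of the elements of $\operatorname{Aut}F$. So $\operatorname{Aut}F$ is finite and $F$ has property (P). Now apply Proposition 4. ∎

*Proof of Theorem 4.* This follows from Propositions 3 and 4. ∎

*Proof of Theorem 5.* The upper bound follows from [T, Theorem 3]. The forms excluded there have infinite automorphism group.

For the lower bound, choose $B\asymp m^{1/d}$ so that $|F(x)|\le m$ whenever $|x|\le B$. Let $\eta>0$ be small. For $x\ne0$ write
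$$(L_1(x))=\mathfrak s(x)\,\mathfrak r(x),$$
where $\mathfrak s(x)$ is the part lying above the primes $p\le B^\eta$. As in [EM], we first show that this part is usually small.

The integer form $f=N_{K/\mathbb Q}L_1$ has no non-trivial rational zero. Fix $x_2,\dots,x_n$ and write $f=a\prod_i(x_1-\alpha_i)$, where $a=f(1,0,\dots,0)\ne0$. For each $p\le B^\eta$ extend the valuation $v_p$ to $\overline{\mathbb Q}$. For each such $p$ and each $i$, discard one integer $x_1^*\in[-B,B]$ which maximizes $v_p(x_1-\alpha_i)$.

Every other $x_1$ satisfies $v_p(x_1-\alpha_i)\le v_p(x_1-x_1^*)$. The sum of the right side over these $x_1$ is at most $2B/(p-1)$. So after $O(B^{n-1+\eta})$ vectors have been discarded, the remaining ones satisfy
$$\sum_x\log N\mathfrak s(x)\ll B^n\Big(1+\sum_{p\le B^\eta}\frac{\log p}{p-1}\Big)\ll B^n(1+\eta\log B).$$
The implied constants do not depend on $\eta$. If $\eta$ is small enough, then $N\mathfrak s(x)\le B^{1/5}$ for $\gg B^n$ non-zero vectors $x$. This is still true after we discard the exceptions in Lemma 7 for $\Psi=L_1$. Call the remaining vectors good.

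Fix a value $h=F(x)\ll B^d$. The number $L_1(x)$ divides a fixed integer multiple of $h$, which has $O(1)$ prime factors exceeding $B^\eta$, counted with multiplicity. So there are $O(1)$ possibilities for $\mathfrak r(x)$.

Suppose two good vectors $x$ and $y$ have the same value $h$ and the same $\mathfrak r$. Then $L_1(x)/L_1(y)\in\Lambda$, and Lemma 7 shows that they are equivalent. Since $\operatorname{Aut}F$ is finite, $F$ takes each value $O(1)$ times on the good vectors. Hence $R_F(m)\gg B^n\gg m^{n/d}$. ∎

## 5. Some Examples

Let $\ell=[r/2]$, and consider the form
$$\sum_{i=1}^{\ell+1}\big(z_{2i-1}^d-z_{2i}^d\big),$$
with the extra term $z_{r+2}^d$ when $r$ is odd. It defines a smooth hypersurface of dimension $r$ containing a rational $\ell$-plane. Thus $N(X,B)\gg B^{\ell+1}$, and the exponent in Theorem 2 cannot be lowered for any $r$ or $d$.

Next let $\alpha$ be an algebraic integer of degree $d>n(n-1)$, where $n\ge2$, and put
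$$F=N_{\mathbb Q(\alpha)/\mathbb Q}(x_1+\alpha x_2+\dots+\alpha^{n-1}x_n).$$
This form has no non-trivial rational zero, and any $n$ of its linear factors are linearly independent.

On a rational subspace of dimension $k$, no factor vanishes identically, and at most $n-1$ factors vanish at any point of the unit sphere. Since $k(n-1)<d$, Hölder's inequality shows that $|F|^{-k/d}$ is integrable over that sphere. So $F$ is of finite type.

An automorphism of $F$ permutes the factors up to scalars. One which fixes them all is itself a scalar, and so equals $\pm I$. Hence $\operatorname{Aut}F$ is finite. Theorem 5 gives $R_F(m)\asymp m^{n/d}$, and Theorem 4 gives the asymptotic formula (2) when $d\ge(2n)^{4n}$.

Finally, $F=x_1^2+x_2^2$ is of finite type but has infinitely many rational automorphisms. Landau's theorem gives $R_F(m)\asymp m/\sqrt{\log m}$. The hypothesis on $\operatorname{Aut}F$ therefore cannot simply be dropped from Theorem 5.
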